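\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{question}[thm]{Question}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\newcommand{\bfparagraph}[1]{\par\medskip\noindent{\bfseries #1}}

\title[Lattices are not extremal on nondegenerate curves]
{Lattices are not extremal for fractal sets on nondegenerate curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In the plane, lattice examples give the sharp exponents both for exceptional sets of projections and for the Fourier decay of fractal measures on curves of nonzero curvature. We show that both statements fail for nondegenerate curves in $\R^d$ of arbitrarily high finite smoothness.

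For $d\geq 10$, we construct a curve of directions whose exceptional sets exceed those of the lattice examples in Hausdorff dimension, by a factor that tends to $3/2$ as $d\to\infty$. For $d\geq 66$, we construct an $s$-Frostman measure on a nondegenerate curve for which the Vinogradov exponent $d(d+1)s/2$ fails in every $L^p$. Both curves are small perturbations of the moment curve. In contrast, we prove that over function fields of large characteristic the lattice exponent for sumsets is correct for the moment curve itself, for all $d$ and $s$.
\end{abstract}

\maketitle

\section{Introduction}

Several sharp estimates of planar fractal geometry say that nothing is worse than a lattice. Kaufman and Mattila \cite{KM} used neighbourhoods of lattices and directions of rational slope to build sets with many small projections. Almost fifty years later, the work of Orponen--Shmerkin \cite{OS} and Ren--Wang \cite{RW} showed that this construction is optimal. The Fourier transform of an $s$-dimensional measure on the parabola has a similar history. Orponen \cite{Orp} observed that lattice points limit its average decay to the exponent $\min(3s,1+s)$, and Orponen, Puliatti and Py\"or\"al\"a \cite{OPP} proved the matching bound. They asked whether the parabola may be replaced by any curve of nonzero curvature. This was confirmed by Orponen, Py\"or\"al\"a and Yi \cite{OPY} for $C^3$ curves, and by Zhao and Zhao \cite{ZZ} for $C^2$ curves.

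In $\R^d$, both problems concern fractal subsets of a nondegenerate curve. The first becomes the restricted projection problem of F\"assler and Orponen \cite{FO}. Gan, Guo and Wang \cite{GGW} proved that almost every projection has the expected dimension. Estimates of Kaufman type are due to Pramanik--Yang--Zahl \cite{PYZ} for $d=3$ and to Zahl \cite{Zahl} in general, and further bounds for three-parameter families appear in \cite{GHORT,Xie}. For the second problem, Algom and Khalil \cite{AK} treated self-similar measures. To our knowledge, no sharp exponent covering all sets and measures has been published for $d\geq 3$. The lattice examples extend to every dimension, however, so there is an obvious candidate for each exponent.

We show that in high dimension both candidates are wrong for the class of nondegenerate $C^N$ curves, however large $N$ is.

The idea of adapting a curve of finite smoothness to a lattice goes back to Jarn\'ik \cite{Jar}, whose convex curves contain more lattice points than an analytic arc can \cite{BP}. Our mechanism is different. The lattice points are already on the curve and we do not move them. We change one derivative at each of them, so as to create a linear relation between different scales.

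\subsection{Statement of the main results}
We write the moment curve and its derivative as
\[
\Gamma(\theta)=\Bigl(\theta,\frac{\theta^2}{2!},\dots,\frac{\theta^d}{d!}\Bigr),
\qquad
e(\theta)=\Gamma'(\theta)=\Bigl(1,\theta,\dots,\frac{\theta^{d-1}}{(d-1)!}\Bigr).
\]

\bfparagraph{Restricted projections.}
Call $\gamma\colon[0,1]\to\R^d$ a \emph{nondegenerate curve of directions} if $\det(\gamma,\gamma',\dots,\gamma^{(d-1)})$ never vanishes, and set $\pi_\theta(\xi)=\xi\cdot\gamma(\theta)$.

The lattice example for $\gamma=e$ is as follows. If $\theta\in\delta^s\Z$ and $\xi\in\prod_{j=0}^{d-1}\delta^{t-js}\Z$, then $\pi_\theta(\xi)\in\frac1{d!}\delta^t\Z$. The unit cube contains about $\delta^{-a_d(s,t)}$ such points $\xi$, where
\[
a_d(s,t)=\sum_{j=0}^{d-1}\max(t-js,0).
\]
The question is whether this is the worst case.

\begin{question}\label{q:proj}
Let $\gamma$ be a nondegenerate curve of directions and $s,t\in(0,1)$. Let $\Theta\subseteq[0,1]$ and $E\subseteq\R^d$ be compact, with $\dim\Theta\geq s$ and $\dim E>a_d(s,t)$. Is there $\theta\in\Theta$ such that $\dim\pi_\theta E>t$?
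\end{question}

For $d=2$, the positive answer is the sharp projection theorem of Ren and Wang \cite{RW}.

\begin{thm}[Large exceptional sets]\label{thm:proj}
Let $N\geq d\geq 10$, $0<s\leq\frac1{2N}$, $\frac56\leq t<1$ and $\eps>0$. There exist a nondegenerate curve of directions $\gamma$ of class $C^N$ with $\|\gamma-e\|_{C^N}\leq\eps$, and compact sets $\Theta\subseteq[0,1]$ and $E\subseteq\R^d$, such that $\dim\Theta=s$,
\[
\dim E\ \geq\ a_d(s,t)+d\Bigl(\frac{d-9}{6}\,s-(1-t)\Bigr),
\]
and $\dim\pi_\theta E\leq t$ for every $\theta\in\Theta$.

In particular, the answer to Question \ref{q:proj} is negative when $1-t<(d-9)s/6$.
\end{thm}

To see the size of the failure, let $t$ tend to $1$ and consider sets $E$ of small codimension $\kappa$. In the lattice example, the set of $\theta$ with $\dim\pi_\theta E<1$ has dimension close to $\frac{2\kappa}{d(d-1)}$. In Theorem \ref{thm:proj} this becomes $\frac{3\kappa}{d(d+3)}$.

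The graphs of the functions $\theta\mapsto\xi\cdot\gamma(\theta)$ form a $d$-parameter family of plane curves, no two of which share a $(d-1)$-jet. The lattice bound also fails for the Furstenberg sets of this family.

\begin{corollary}[Small Furstenberg sets]\label{cor:furst}
In Theorem \ref{thm:proj}, there is moreover a compact set $F\subseteq\R^2$ with $\dim F\leq s+t$ that meets the graph of $\theta\mapsto\xi\cdot\gamma(\theta)$ in a set of dimension $s$, for every $\xi\in E$.
\end{corollary}

\bfparagraph{Fourier decay.}
Call $\gamma\colon[0,1]\to\R^d$ a \emph{nondegenerate curve} if $\det(\gamma',\dots,\gamma^{(d)})$ never vanishes. A probability measure $\sigma$ is \emph{$s$-Frostman} if $\sigma(B(y,r))\leq Cr^s$ for some $C$ and all $y,r$.

Here the lattice example is $\Gamma(\delta^s\Z\cap[0,1])$, which lies in $\frac1{d!}\prod_{j=1}^d\delta^{js}\Z$. Its $k$-fold sumset is covered by $O_k(\delta^{-b_d(s)})$ balls of radius $\delta$, where
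\[
b_d(s)=\sum_{j=1}^d\min(js,1).
\]
For $s\leq 1/d$ this equals $d(d+1)s/2$, the exponent of Vinogradov's mean value theorem.

\begin{question}\label{q:fourier}
Let $\sigma$ be an $s$-Frostman measure on a nondegenerate curve in $\R^d$, and let $b<b_d(s)$. Is there $p<\infty$ such that $\int_{B(0,R)}|\widehat\sigma|^p=O(R^{d-b})$ as $R\to\infty$?
\end{question}

For $d=2$ the answer is positive, by \cite[Theorem 1.1]{OPP}, \cite[Theorem 1.16]{OPY} and \cite[Theorem 1.1]{ZZ}.

\begin{thm}[Failure of the Vinogradov exponent]\label{thm:fourier}
Let $N\geq d\geq 66$, $0<s\leq\frac1N$ and $\eps>0$. There exist a nondegenerate curve $\gamma$ of class $C^N$ with $\|\gamma-\Gamma\|_{C^N}\leq\eps$, and an $s$-Frostman measure $\sigma$ on $\gamma([0,1])$, such that for every $p\in[1,\infty)$,
\[
\limsup_{R\to\infty}\frac{\log\int_{B(0,R)}|\widehat\sigma|^p}{\log R}\ \geq\ d-b_d(s)+\frac{d(d-65)}{10}\,s .
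\]
In particular, the answer to Question \ref{q:fourier} is negative.
\end{thm}

\bfparagraph{The moment curve over function fields.}
One may wonder whether a more careful construction could do without the perturbation. In the function field model, where $T^L$ plays the role of $\delta$, we prove that this is impossible for sumsets.

\begin{thm}[The lattice exponent for the moment curve]\label{thm:ff}
Let $d,L\geq2$, $s\in(0,1]$ and $C\geq1$. The following holds for every sufficiently large prime $q$. Let $\sigma$ be a probability measure on $\cO=\F_q[T]/(T^L)$ such that
\begin{equation}\label{eq:ff-frostman}
\sigma(a+T^n\cO)\leq C\,q^{-1-s(n-1)}\qquad(a\in\cO,\ 1\leq n\leq L).
\end{equation}
Then the additive subgroup of $\cO^d$ generated by $\Gamma(\supp\sigma)$ has at least $q^{\,d+(L-1)b_d(s)}$ elements.
\end{thm}

When $s(L-1)$ is an integer, the bound is attained by the uniform measure on polynomials of degree at most $s(L-1)$. It fails for the perturbed curve, as we check at the end of Section \ref{sec:main}.

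\bfparagraph{Further discussions.}
The curves we construct have roughly $1/s$ derivatives. Our results do not settle Questions \ref{q:proj} and \ref{q:fourier} for $C^\infty$ curves, for the real moment curve, or in small dimension. Nor do they identify the sharp exponents for $C^N$ curves. They do show that a positive answer for the moment curve, for large $d$ and all $s$, cannot come from an argument that is stable under small $C^N$ perturbations with $N$ fixed.

\subsection{Ideas of the proof}
Let $J$ be the matrix with $e'=Je$. Take a large integer $Q$, and put $\tau=Q^{-1/s}$ and $\delta=\tau^3$. The parameters $x+\tau c$, with $x\in Q^{-1}\Z$ and $c\in Q^{-2}\Z$ both in $[0,1]$, form an $s$-dimensional set at scale $\delta$. For these parameters,
\[
e(x+\tau c)=e(x)+\tau\,cJe(x)+\tfrac12\tau^2c^2J^2e(x)+O(\delta).
\]
Each of the three terms ranges over a piece of a lattice with $Q^{d^2/2+O(d)}$ points. The total is $\delta^{-s(d^2/2+O(d))}$, which agrees with the lattice example to leading order in $d$. The variable $c$ only affects the term $O(d)$. So for large $d$, what matters is the \emph{number} of lattices.

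We eliminate one of them. Multiplying by the scalar $1+\tau c^2$ does not change the direction, and after a change of parameter it makes $c^2$ appear already at order $\tau$. The term of order $\tau^2$ is then a fixed linear function of the term of order $\tau$, except for a defect that is linear in $c$. We cancel the defect by tilting the tangent vector at $x$ by $O(\tau)$. The tilt is spread over an arc of length $1/Q$, so it costs only $\tau Q^{N-1}$ in the $C^N$ norm. Two lattices remain, and $E$ is built from their duals.

In Theorem \ref{thm:fourier} we may not multiply by a scalar. A nonlinear change of parameter takes over this role and reduces five lattices to four.

For Theorem \ref{thm:ff}, we place a large part of $\supp\sigma$ on an algebraic variety and differentiate along it. Derivatives of order $j$ contribute to the $j$-th step of the osculating flag, at every scale that is a sum of $j$ branching scales of the variety. Mann's theorem \cite{Mann} counts these scales. Macbeath's addition theorem, a continuous relative of Mann's, is used for the planar problem in \cite{ZZ}.

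\subsection{Organization of the paper}
Section \ref{sec:one} describes the perturbation at a single scale. Section \ref{sec:many} iterates it and estimates Hausdorff dimensions. Section \ref{sec:alg}, which is independent of these two, studies algebraic families on the moment curve. The results above are deduced in Section \ref{sec:main}.

\subsection{Conventions and notations}
For subsets of Euclidean space, $\dim$ is Hausdorff dimension. Balls are closed. Coordinates on $\R^d$ are numbered from $0$ to $d-1$, and
\[
J(y_0,\dots,y_{d-1})=(0,y_0,\dots,y_{d-2}),\qquad D=\frac{d(d-1)}2 .
\]
Thus $e(x+h)=\exp(hJ)e(x)$. Scalars are identified with scalar matrices. The dual of a lattice $\Lambda$ is $\Lambda^*=\{\xi:\xi\cdot\Lambda\subseteq\Z\}$. Constants in $O(\cdot)$, $\ll$ and $\asymp$ may depend on $d,N,s,t$, and any other dependence is shown by a subscript.

\section{Perturbation at a single scale}\label{sec:one}

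This section provides the two identities behind our examples, and the sets of parameters to which they are applied.

\subsection{Lattices}
For integers $Q\geq1$ and $m\geq0$, set
\[
\Lambda_m=\Lambda_m(Q)=\frac1{48\,d!}\prod_{j=0}^{d-1}Q^{-m-j}\Z .
\]
For $\rho\geq1$ we have
\begin{equation}\label{eq:count}
\sharp\bigl(\Lambda_m\cap B(0,\rho)\bigr)\ll\rho^d\,Q^{D+dm}.
\end{equation}

\begin{lemma}\label{lem:lattice}
Let $l\geq1$ be an integer, $x\in Q^{-1}\Z$ and $c\in Q^{-l}\Z$. Let $A$ be a polynomial in two variables, with coefficients in $\frac1{48}\Z$ and degree at most $n$ in the first variable. Then $A(c,J)e(x)\in\Lambda_{ln}$. Moreover $\Gamma(x)\in\Lambda_1$.
\end{lemma}

\begin{proof}
The coordinate of index $j$ of $J^ie(x)$ is $x^{j-i}/(j-i)!$ if $i\leq j$, and $0$ otherwise. That of $\Gamma(x)$ is $x^{j+1}/(j+1)!$.
\end{proof}

\subsection{Two identities}
In the next two lemmas, $x,c,\tau\in[0,1]$.

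\begin{lemma}[From three lattices to two]\label{lem:id1}
Let $h=\tau c/(1+\tau c^2)$ and $B=1+\frac12\tau J^2$. Then
\[
(1+\tau c^2)\bigl(e(x+h)+\tfrac12\tau h\,J^3e(x)\bigr)=e(x)+\tau B\,(c^2+cJ)\,e(x)+O(\tau^3).
\]
\end{lemma}

\begin{proof}
Put $v=1+\tau c^2$. Then $vh=\tau c$ and $vh^2=\tau^2c^2+O(\tau^3)$. Hence
\[
v\bigl(\exp(hJ)+\tfrac12\tau hJ^3\bigr)
=1+\tau c^2+\tau cJ+\tfrac12\tau^2c^2J^2+\tfrac12\tau^2cJ^3+O(\tau^3),
\]
and the right-hand side is $1+\tau B(c^2+cJ)+O(\tau^3)$.
\end{proof}

\begin{lemma}[From five lattices to four]\label{lem:id2}
Let
\[
h=\tau c+\tau^2c^3-\tfrac12\tau^3c^5,\qquad P=-\tfrac{25}{48}\tau J^3+\tfrac{29}{48}\tau^2J^5,
\]
and set $B_2=1+\frac16\tau^2J^4$, $B_3=1-\tau J^2$ and
\[
A_1=c,\qquad A_2=c^3+\tfrac12c^2J,\qquad A_3=-\tfrac12c^5+c^4J+\tfrac16c^3J^2-\tfrac{25}{48}c^2J^3 .
\]
Then
\[
\Gamma(x+h)+h^2Pe(x)=\Gamma(x)+\bigl(\tau A_1+\tau^2B_2A_2+\tau^3B_3A_3\bigr)e(x)+O(\tau^5).
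\]
More precisely, the error is a polynomial in $x,c,\tau$ that is divisible by $\tau^5$.
\end{lemma}

\begin{proof}
We compute modulo $\tau^5$. By Taylor's formula, the left-hand side equals $\Gamma(x)+Ue(x)$ with
\[
U=h+h^2\bigl(\tfrac12J+P\bigr)+\tfrac16h^3J^2+\tfrac1{24}h^4J^3 .
\]
The powers of $h$ are
\[
h^2=\tau^2c^2+2\tau^3c^4,\qquad h^3=\tau^3c^3+3\tau^4c^5,\qquad h^4=\tau^4c^4 ,
\]
the two terms in $\tau^4c^6$ having cancelled in $h^2$. Therefore $U=\sum_{i=1}^4\tau^iA_i$, where
\[
A_4=\tfrac12c^5J^2+\bigl(\tfrac1{24}-\tfrac{25}{24}\bigr)c^4J^3+\tfrac{29}{48}c^2J^5 .
\]
On the other hand,
\[
\tfrac16J^4A_2-J^2A_3=\tfrac12c^5J^2-c^4J^3+\bigl(\tfrac16-\tfrac16\bigr)c^3J^4+\bigl(\tfrac1{12}+\tfrac{25}{48}\bigr)c^2J^5=A_4 .
\]
Substituting this expression for $A_4$ gives the lemma.
\end{proof}

The important point is that $B$, $B_2$ and $B_3$ depend neither on $x$ nor on $c$.

\subsection{Clusters of parameters}\label{ss:clusters}
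Let $N\geq2$ and $0<s\leq1/N$. Fix a closed interval $I\subseteq[0,1]$ of length $|I|>0$, and $l\in\{2,4\}$. For a large integer $Q$, define
\[
X=\bigl\{x\in Q^{-1}\Z:\ [x-\tfrac1{2Q},x+\tfrac1{2Q}]\subseteq I\bigr\},\qquad
\tau=(\sharp X)^{-1/s},\qquad \delta=\tau^{l+1}.
\]
Then
\begin{equation}\label{eq:Qtau}
\tfrac12Q|I|\leq\tau^{-s}\leq Q|I| .
\end{equation}
Let $h(c)$ be the function of Lemma \ref{lem:id1} if $l=2$, and that of Lemma \ref{lem:id2} if $l=4$. In both cases $h(0)=0$, and $\tau/2\leq h'\leq2\tau$ on $[0,1]$ once $Q$ is large. The \emph{children} of $I$ are the intervals
\[
x+h(c)+[0,\delta],\qquad x\in X,\quad c\in Q^{-l}\Z\cap[0,1).
\]
Those with a given $x$ form the \emph{cluster} of $x$.

\begin{lemma}\label{lem:children}
If $Q$ is large enough in terms of $I$ and $s$, the following hold.
\begin{enumerate}
\item[(a)] The cluster of $x$ lies in $[x,x+\frac1{4Q}]$. Each child is at distance greater than $\delta$ from the other children and from $\R\setminus I$.
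\item[(b)] The number of children lies between $\delta^{-s}$ and $(2/|I|)^l\delta^{-s}$.
\item[(c)] For $r\geq\delta$, the proportion of children that meet a given interval of length $2r$ is $O(r/|I|+r^s)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The cluster of $x$ lies in $[x,x+3\tau]$, and the left endpoints of its members are at least $\tau Q^{-l}/2$ apart. Since $s<1$, \eqref{eq:Qtau} gives $\tau Q\to0$ as $Q\to\infty$, and so $\delta/(\tau Q^{-l})=(\tau Q)^l\to0$. This proves (a). There are $\tau^{-s}Q^l$ children, so (b) follows from \eqref{eq:Qtau}.

An interval of length $2r$ meets $O(Qr+1)$ clusters, which is a proportion $O(r/|I|+\tau^s)$ of them. This proves (c) for $r\geq\tau$. If $\delta\leq r\leq\tau$, the interval meets at most one cluster and $O(1+rQ^l/\tau)$ of its members. The proportion is then $O(\delta^s+\tau^{s-1}r)$, and both terms are at most $r^s$.
\end{proof}

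Fix a smooth function $\chi$ supported in $(-\frac12,\frac12)$ and equal to $1$ on $[-\frac14,\frac14]$. Given $k\in\{1,2\}$ and vectors $w_x=O(\tau)$ indexed by $x\in X$, put
\begin{equation}\label{eq:eta}
\eta(\theta)=\sum_{x\in X}\chi\bigl(Q(\theta-x)\bigr)\,(\theta-x)^k\,w_x .
\end{equation}
The summands have disjoint supports contained in $I$, and $\eta(\theta)=(\theta-x)^kw_x$ on the cluster of $x$. Since $\tau\ll_I Q^{-1/s}\leq Q^{-N}$, we have
\begin{equation}\label{eq:small}
\|\eta\|_{C^N}\ll\tau Q^{N-1}\longrightarrow0\qquad\text{as }Q\to\infty .
\end{equation}

\section{From one scale to Hausdorff dimension}\label{sec:many}

We construct the curve and the set $\Theta$ of Theorem \ref{thm:proj}. We then prove the dimension estimate that will be applied to $E$.

\subsection{The curve and the exceptional set}\label{ss:curve}
Let $N,d,s,\eps$ be as in Theorem \ref{thm:proj}. For a curve $\gamma$, let $W_\gamma$ be the matrix with columns $\gamma,\gamma',\dots,\gamma^{(d-1)}$. After decreasing $\eps$, we may assume that whenever $\|\gamma-e\|_{C^N}\leq\eps$, the matrix $W_\gamma W_e^{-1}$ is within $\frac12$ of the identity on $[0,1]$, in operator norm. Such a curve is a nondegenerate curve of directions. If it is polynomial of degree at most $d-1$ on some interval, then it equals $Me$ there for a constant matrix $M$. As $M=W_\gamma W_e^{-1}$, we have $\|M^{\pm1}\|\leq2$.

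After one perturbation, the matrix $M$ differs from one cluster to the next. For this reason we treat the intervals one at a time, each at its own scale.

Start with $\gamma_0=e$, $\delta_0=1$, and a list containing the single interval $I_1=[0,1]$. Before step $n$, the intervals of the list with index at least $n$ are pairwise disjoint, and $\gamma_{n-1}$ is polynomial of degree at most $d-1$ on each of them. Write $\gamma_{n-1}=M_ne$ on $I_n$. Step $n$ consists of the following.
\begin{itemize}
\item Apply \S\ref{ss:clusters} to $I_n$, with $l=2$ and a large integer $Q_n$. This defines $\tau_n$ and $\delta_n=\tau_n^3$. Append the children of $I_n$ to the end of the list.
\item Define $\eta_n$ by \eqref{eq:eta} with $k=1$ and $w_x=\frac12\tau_nM_nJ^3e(x)$. Set $\gamma_n=\gamma_{n-1}+\eta_n$.
\end{itemize}
The function $\eta_n$ is supported in $I_n$ and is affine on each child, so the process can continue. By \eqref{eq:small}, we may take $Q_n$ so large that Lemma \ref{lem:children} applies and
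\begin{equation}\label{eq:choice}
\|\eta_n\|_{C^N}\leq2^{-n}\eps\,\delta_{n-1},\qquad
\delta_n\leq\tfrac12\delta_{n-1},\qquad
\log Q_n\geq n\bigl(n+|\log\delta_{n-1}|\bigr).
\end{equation}
We remain free to take $Q_n$ larger in terms of the previous choices. Since $|I_n|\geq\delta_{n-1}$, \eqref{eq:Qtau} and \eqref{eq:choice} give, as $n\to\infty$,
\begin{equation}\label{eq:o1}
Q_n=\tau_n^{-s+o(1)},\qquad \delta_{n-1}=\tau_n^{o(1)},\qquad 2^n=\tau_n^{o(1)} .
\end{equation}

The curves $\gamma_n$ converge in $C^N$ to a curve $\gamma$ with $\|\gamma-e\|_{C^N}\leq\eps$. The intervals $I_n$ form a tree with finite generations. Let $\Theta$ be the compact set of points that lie in an interval of every generation.

\begin{proposition}\label{pr:curve}
We have $\dim\Theta=s$. Moreover, let $B_n=1+\frac12\tau_nJ^2$. For every child $I'$ of $I_n$ there are $v\in[1,2]$, $y_0\in\Lambda_0(Q_n)$ and $y_1\in\Lambda_4(Q_n)$, with $y_0,y_1=O(1)$, such that
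\begin{equation}\label{eq:two}
v\,\gamma(\theta)=M_ny_0+\tau_nM_nB_ny_1+O(\delta_n)\qquad\text{for all }\theta\in I' .
\end{equation}
\end{proposition}

\begin{proof}
Write $I'=x+h+[0,\delta_n]$ with $h=h(c)$. By \eqref{eq:choice} we have $\|\gamma-\gamma_n\|_\infty\ll\delta_n$, and $\gamma_n$ is $O(1)$-Lipschitz. So for $\theta\in I'$,
\[
\gamma(\theta)=\gamma_n(x+h)+O(\delta_n)=M_n\bigl(e(x+h)+\tfrac12\tau_nhJ^3e(x)\bigr)+O(\delta_n).
\]
Lemmas \ref{lem:id1} and \ref{lem:lattice} now give \eqref{eq:two}, with $v=1+\tau_nc^2$, $y_0=e(x)$ and $y_1=(c^2+cJ)e(x)$.

Let $\mu$ be the probability measure on $\Theta$ that shares the mass of each interval equally among its children. By Lemma \ref{lem:children}(b), $\mu(I_n)\leq|I_n|^s$ for all $n$. Given $\theta\in\Theta$ and $r\in(0,1]$, let $I_n$ be the smallest interval of the tree that contains $\theta$ and has length at least $r$. Then $\delta_n<r\leq|I_n|$. Lemma \ref{lem:children}(a), applied to the parent of $I_n$ if $n>1$, shows that $\Theta\cap B(\theta,r)\subseteq I_n$. By Lemma \ref{lem:children}(c),
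\[
\mu(B(\theta,r))\ll|I_n|^s\bigl(r/|I_n|+r^s\bigr)\leq2r^s .
\]
Hence $\dim\Theta\geq s$.

Conversely, for every $n_0$, the set $\Theta$ is covered by the children of the intervals $I_n$ with $n\geq n_0$. By Lemma \ref{lem:children}(b) and \eqref{eq:o1}, $I_n$ has $\delta_n^{-s+o(1)}$ children. Since $\sum_n\delta_n^\kappa<\infty$ for every $\kappa>0$, we get $\dim\Theta\leq s$.
\end{proof}

\subsection{Nested neighbourhoods of lattices}
We say that a lattice in $\R^d$ has \emph{sides} $\lambda_0,\dots,\lambda_{d-1}$ if it is the image of $\prod_j\lambda_j\Z$ under a linear map $G$ with $\|G^{\pm1}\|\leq4$.

\begin{lemma}\label{lem:cantor}
There is $C_0=C_0(d)>1$ with the following property. Let $1=\rho_0>\rho_1>\cdots$ be positive numbers. For $i\geq1$, let $\cL_i$ be a lattice whose sides $\lambda_{i,j}$ all lie in $[C_0\rho_i,\rho_{i-1}/C_0]$. Set
\[
E=B(0,1)\cap\bigcap_{i\geq1}\bigl(\cL_i+B(0,\rho_i)\bigr),\qquad
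\omega_i=C_0^{\,i}\prod_{k=1}^i\prod_{j=0}^{d-1}\frac{\lambda_{k,j}}{\rho_{k-1}} .
\]
Then $\dim E\geq\liminf_{i\to\infty}\log\omega_i/\log\rho_i$.
\end{lemma}

\begin{proof}
Let $B(0,1)$ be the only ball of generation $0$. The balls of generation $i$ are the balls $B(z,\rho_i)$, with $z\in\cL_i$, that lie in a ball of generation $i-1$. If $C_0$ is large they are pairwise disjoint, and each ball of generation $i-1$ contains at least $C_0^{-1}\prod_j(\rho_{i-1}/\lambda_{i,j})$ of them. Sharing mass equally at each stage gives a probability measure on $E$ for which each ball of generation $i$ has mass at most $\omega_i$.

Let $\rho_i\leq r\leq\rho_{i-1}$. By counting the points of $\cL_i$ in a ball of radius $2r$, we see that any ball of radius $r$ has mass $O(f(r))$, where
\[
f(r)=\omega_i\prod_{j}\max(1,r/\lambda_{i,j}).
\]
We have $f(\rho_i)=\omega_i$ and $f(\rho_{i-1})=C_0\omega_{i-1}$. For any $a$, the function $\log(f(r)r^{-a})$ is convex in $\log r$, so its maximum is attained at $r=\rho_i$ or $r=\rho_{i-1}$. If $a$ is smaller than the lower limit in the statement, then $\omega_i\leq\rho_i^a$ for large $i$, and so $f(r)\leq C_0r^a$ for small $r$. The mass distribution principle gives $\dim E\geq a$.
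\end{proof}

\section{Algebraic families on the moment curve}\label{sec:alg}

This section bounds from below the linear span of an algebraic family of points on the moment curve. Let $d,L\geq2$, and let $k$ be an algebraically closed field of characteristic $q>d^L$. For a field $K\supseteq k$, write $\cO_K=K[T]/(T^L)$. We identify $\cO_k$ with $k^L$ by taking coefficients.

We use three standard consequences of B\'ezout's inequality; see \cite{Heintz}.
\begin{enumerate}
\item[(B1)] If a subset of $k^L$ is defined by equations of degree at most $d$, then the degrees of its irreducible components sum to at most $d^L$.
\item[(B2)] The closure of a linear image of an irreducible variety $Y$ has degree at most $\deg Y$.
\item[(B3)] An irreducible affine variety $Y$ of dimension $r$ has at most $q^r\deg Y$ points with coordinates in $\F_q$.
\end{enumerate}
The last one follows by induction on $r$, slicing $Y$ along a coordinate that is not constant on it.

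\begin{proposition}\label{pr:span}
Let $Y\subseteq\cO_k$ be an irreducible variety of degree at most $d^L$. Let $r_n$ be the dimension of the closure of its image modulo $T^n$, with $r_0=0$, and put $A=\{0\leq n<L:r_{n+1}>r_n\}$. Then every $k$-linear subspace $S\subseteq\cO_k^d$ that contains $\Gamma(Y)$ satisfies
\[
\dim_kS\geq\sum_{j=1}^d\sharp\bigl(jA\cap[0,L)\bigr),
\]
where $jA=A+\dots+A$ is the $j$-fold sumset.
\end{proposition}

\begin{proof}
Let $K=k(Y)$, let $a_0,\dots,a_{L-1}\in K$ be the coordinate functions, and put $a=\sum_na_nT^n\in\cO_K$. An index $n$ belongs to $A$ exactly when $a_n$ is transcendental over $k(a_0,\dots,a_{n-1})$. So $(a_i)_{i\in A}$ is a transcendence basis of $K$. For $n\notin A$, the element $a_n$ is algebraic over $K_n=k(a_i:i\in A,\ i<n)$. The projection of $Y$ to the corresponding coordinates, together with the coordinate of index $n$, is dense in a hypersurface. By (B2), this hypersurface has degree at most $d^L<q$. Hence $a_n$ is separable over $K_n$.

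It follows that for $i\in A$, the partial derivative with respect to $a_i$ extends to a $k$-derivation $\partial_i$ of $K$. We have $\partial_ia_i=1$, and $\partial_ia_n=0$ for $n<i$. When $n\notin A$, the latter holds because $\partial_i$ vanishes on $K_n$ and $a_n$ is separable over $K_n$. Let $\partial_i$ act on $\cO_K$ through the coefficients. Then
\[
v_i:=\partial_ia\in T^i+T^{i+1}\cO_K .
\]

The space $S_K=S\otimes_kK$ contains $\Gamma(a)$ and is stable under every $\partial_i$. The vectors $\Gamma'(a),\dots,\Gamma^{(d)}(a)$ form a unitriangular matrix, so they are a basis of the $\cO_K$-module $\cO_K^d$. Let $V_j$ be the submodule spanned by the first $j$ of them. By the chain rule and induction on $j\leq d$, for any $i_1,\dots,i_j\in A$,
\[
\partial_{i_1}\cdots\partial_{i_j}\Gamma(a)\in v_{i_1}\cdots v_{i_j}\,\Gamma^{(j)}(a)+V_{j-1}.
\]
Therefore, for every $n\in jA\cap[0,L)$, the image of $S_K\cap V_j$ in $V_j/V_{j-1}\cong\cO_K$ contains an element of $T^n+T^{n+1}\cO_K$. These elements are linearly independent over $K$. Summing over $j$ proves the proposition.
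\end{proof}

\section{Proof of the main statements}\label{sec:main}

\subsection{Restricted projections}

\begin{proof}[Proof of Theorem \ref{thm:proj}]
Let $\gamma$ and $\Theta$ be as in \S\ref{ss:curve}. Put $\rho_0=1$ and, for $n\geq1$,
\begin{align*}
\cL_{2n-1}&=\delta_n^t\,\tau_n^{-1}\bigl(M_nB_n\Lambda_4(Q_n)\bigr)^*,&\rho_{2n-1}&=\tau_n^2,\\
\cL_{2n}&=\delta_n^t\,\bigl(M_n\Lambda_0(Q_n)\bigr)^*,&\rho_{2n}&=\tau_n^3=\delta_n .
\end{align*}
Let $E$ be the compact set defined from these data as in Lemma \ref{lem:cantor}.

\smallskip\noindent\emph{Step 1: the projections are small.}
Let $I'$ be a child of $I_n$, with $v,y_0,y_1$ as in Proposition \ref{pr:curve}. Every $\xi\in E$ is within $\delta_n$ of $\cL_{2n}$ and within $\tau_n^2$ of $\cL_{2n-1}$. So both $\xi\cdot M_ny_0$ and $\xi\cdot\tau_nM_nB_ny_1$ are within $O(\delta_n)$ of $\delta_n^t\Z$. By \eqref{eq:two},
\begin{equation}\label{eq:cover}
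\pi_\theta(\xi)\in v^{-1}\delta_n^t\Z+O(\delta_n)\qquad(\xi\in E,\ \theta\in I').
\end{equation}
Thus for $\theta\in I'$, the set $\pi_\theta E$ is covered by $O(\delta_n^{-t})$ intervals of length $\delta_n$. Each $\theta\in\Theta$ lies in a child of $I_n$ for infinitely many $n$, so $\dim\pi_\theta E\leq t$.

\smallskip\noindent\emph{Step 2: Lemma \ref{lem:cantor} applies.}
Since $\|M_n^{\pm1}\|\leq2$ and $\|B_n^{\pm1}\|\leq2$, the lattices $\cL_{2n-1}$ and $\cL_{2n}$ have sides
\[
48\,d!\;Q_n^{4+j}\,\tau_n^{3t-1}\qquad\text{and}\qquad48\,d!\;Q_n^{j}\,\tau_n^{3t}\qquad(0\leq j\leq d-1).
\]
Keep the choices before step $n$ fixed and let $Q_n\to\infty$, so that $Q_n\asymp_{I_n}\tau_n^{-s}$. For each of the two lattices $\cL_i$, the ratio of the smallest side to $\rho_i$ is at least $\tau_n^{3t-3}$. This tends to infinity because $t<1$. The largest side of $\cL_{2n-1}$ tends to $0$, because $(d+3)s<1<3t-1$. The largest side of $\cL_{2n}$ is $o(\tau_n^2)$, because $(d-1)s<\frac12\leq3t-2$. So the hypothesis of the lemma holds if each $Q_n$ is chosen large enough, which we assume.

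\smallskip\noindent\emph{Step 3: the dimension of $E$.}
Each ratio $\lambda_{k,j}/\rho_{k-1}$ lies in $[\rho_k/\rho_{k-1},1]$. Hence $\delta_{n-1}^d\leq\omega_{2n-2}\leq C_0^{2n}$, and $\omega_{2n-2}=\tau_n^{o(1)}$ by \eqref{eq:o1}. Multiplying the sides found in Step 2 and using \eqref{eq:o1} again, we obtain
\[
\omega_{2n-1}=\tau_n^{\,d(3t-1)-s(D+4d)+o(1)},\qquad
\omega_{2n}=\tau_n^{\,d(6t-3)-s(2D+4d)+o(1)} .
\]
Lemma \ref{lem:cantor} gives $\dim E\geq\min(a',a'')$, where
\[
a'=\frac{d(3t-1)-s(D+4d)}2,\qquad a''=d(2t-1)-\frac{d(d+3)}3\,s .
\]
We have $6(a'-a'')=3d(1-t)+s(D-4d)$, which is positive because $d\geq10$. So $\dim E\geq a''$. Finally, $(d-1)s<t$ gives $a_d(s,t)=dt-Ds$, and therefore
\[
a''-a_d(s,t)=d\Bigl(\frac{d-9}6\,s-(1-t)\Bigr).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:furst}]
Let $F=\{(\theta,\pi_\theta(\xi)):\theta\in\Theta,\ \xi\in E\}$. It is compact, and it meets each of the graphs in a bi-Lipschitz image of $\Theta$. By \eqref{eq:cover}, the part of $F$ above a child of $I_n$ is covered by $O(\delta_n^{-t})$ squares of side $\delta_n$. Hence the part above $I_n$ is covered by $\delta_n^{-s-t+o(1)}$ such squares. For every $n_0$, the parts with $n\geq n_0$ cover $F$. As $\sum_n\delta_n^\kappa<\infty$ for every $\kappa>0$, we get $\dim F\leq s+t$.
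\end{proof}

\subsection{Fourier decay}

\begin{proof}[Proof of Theorem \ref{thm:fourier}]
This time we perturb on the disjoint intervals $I_n=[4^{-n},2\cdot4^{-n}]$, $n\geq1$. Apply \S\ref{ss:clusters} to $I_n$, with $l=4$ and a large integer $Q_n$. This defines $\tau_n$ and $\delta_n=\tau_n^5$. Define $\eta_n$ by \eqref{eq:eta} with $k=2$ and $w_x=Pe(x)$, where $P$ is the matrix of Lemma \ref{lem:id2} for $\tau=\tau_n$. Choose $Q_n$ so large that Lemma \ref{lem:children} applies, $\|\eta_n\|_{C^N}\leq2^{-n}\eps$ and $\log Q_n\geq n^2$. Then
\[
Q_n=\delta_n^{-s/5+o(1)},\qquad 2^n=\delta_n^{o(1)} .
\]
Set $\gamma=\Gamma+\sum_n\eta_n$. Since $N\geq d$, this curve is nondegenerate if $\eps$ is small, which we may assume.

\smallskip\noindent\emph{Step 1: the measure.}
Let $\mu_n$ be the normalized Lebesgue measure on the union of the children of $I_n$. Then $\mu_n(B(\theta,r))\ll4^nr^s$ for all $r\leq1$. This follows from Lemma \ref{lem:children}(c) if $r\geq\delta_n$. If $r<\delta_n$, it holds because the density of $\mu_n$ is at most $\delta_n^{s-1}$, by Lemma \ref{lem:children}(b). Let $\sigma_n=\gamma_*\mu_n$ and
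\[
\sigma=\sum_{n\geq1}7\cdot8^{-n}\sigma_n .
\]
The coordinate of index $0$ of $Pe(x)$ vanishes, so that of $\gamma(\theta)$ is $\theta$. Hence $\sigma$ is an $s$-Frostman probability measure.

\smallskip\noindent\emph{Step 2: the sumsets are small.}
By Lemmas \ref{lem:id2} and \ref{lem:lattice}, every point of $\supp\sigma_n$ has the form
\[
y_0+\tau_ny_1+\tau_n^2B_2y_2+\tau_n^3B_3y_3+O(\delta_n),
\]
where $y_0,y_1,y_2,y_3$ are vectors of norm $O(1)$ in $\Lambda_1,\Lambda_4,\Lambda_{12},\Lambda_{20}$ respectively. The lattices and the matrices $B_2,B_3$ depend only on $n$. A sum of $m$ such points has the same form, with $O_m$ in place of $O$. We have $4D+37d=2d^2+35d$. So by \eqref{eq:count}, the support of the convolution power $\sigma_n^{*m}$ is covered by
\[
O_m\bigl(Q_n^{2d^2+35d}\bigr)=\delta_n^{-b+o(1)}
\]
balls of radius $\delta_n$, where
\[
b=\frac{2d^2+35d}5\,s=b_d(s)-\frac{d(d-65)}{10}\,s .
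\]
The last equality uses $s\leq1/d$.

\smallskip\noindent\emph{Step 3: the Fourier transform is large.}
Fix $p$ and an integer $m\geq p/2$. The measure $\nu=\sigma^{*m}$ satisfies $\nu\geq8^{-mn}\sigma_n^{*m}$. By Step 2 and the Cauchy--Schwarz inequality,
\[
(\nu\otimes\nu)\{(y,y'):|y-y'|\leq2\delta_n\}\geq\delta_n^{\,b+o(1)} .
\]
Choose a Schwartz function $\varphi\geq0$ such that $\varphi\geq1$ on $B(0,2)$ and $\widehat\varphi$ is supported in $B(0,1)$. The left-hand side is at most
\[
\iint\varphi\Bigl(\frac{y-y'}{\delta_n}\Bigr)\,d\nu(y)\,d\nu(y')
=\delta_n^d\int\widehat\varphi(\delta_n\xi)\,|\widehat\sigma(\xi)|^{2m}\,d\xi
\ll\delta_n^d\int_{B(0,1/\delta_n)}|\widehat\sigma|^{p},
\]
where we used $|\widehat\sigma|\leq1$. Taking $R=1/\delta_n$ and letting $n\to\infty$ proves the theorem.
\end{proof}

\subsection{Function fields}
The Schnirelmann density of a set $A\subseteq\Z_{\geq0}$ is $\inf_{n\geq1}\sharp(A\cap[1,n])/n$. Mann's theorem \cite{Mann} states that if two sets contain $0$ and have Schnirelmann densities $\alpha$ and $\beta$, then their sumset has Schnirelmann density at least $\min(\alpha+\beta,1)$.

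\begin{proof}[Proof of Theorem \ref{thm:ff}]
Assume $q>d^L$, and let $k$ be an algebraic closure of $\F_q$. Let $S\subseteq\cO_k^d$ be the $k$-span of $\Gamma(\supp\sigma)$. Since $q$ is prime, the group in the statement has $q^{\dim_kS}$ elements.

The set $\{a\in\cO_k:\Gamma(a)\in S\}$ contains $\supp\sigma$ and is defined by equations of degree at most $d$. By (B1), it has an irreducible component $Y$ with $\deg Y\leq d^L$ and $\sigma(Y)\geq d^{-L}$. Let $r_n$ and $A$ be as in Proposition \ref{pr:span}. By (B2), (B3) and \eqref{eq:ff-frostman},
\[
d^{-L}\leq\sigma(Y)\leq d^Lq^{r_n}\cdot Cq^{-1-s(n-1)}\qquad(1\leq n\leq L).
\]
The numbers $r_n$ are integers. So if $q$ is large in terms of $d,L,s,C$, this forces $r_n\geq1+s(n-1)$ for $1\leq n\leq L$.

Since $r_n=\sharp(A\cap[0,n))$, the set $A$ contains $0$, and $A\cup\Z_{\geq L}$ has Schnirelmann density at least $s$. Applying Mann's theorem $j-1$ times gives
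\[
\sharp\bigl(jA\cap[0,L)\bigr)\geq1+(L-1)\min(js,1).
\]
Proposition \ref{pr:span} now yields $\dim_kS\geq d+(L-1)b_d(s)$.
\end{proof}

\begin{remark}
The perturbation of Lemma \ref{lem:id2} breaks this bound. Let $d\geq66$, take integers $m\geq8$ and $M\geq dm$, and set $s=m/M$, $L=5M$ and $\tau=T^M$. Choose $x$ and $c$ uniformly and independently among the polynomials of degree at most $m$ and $4m$. Since $h(c)\equiv\tau c$ modulo $\tau^2$, the law of $x+h(c)$ satisfies \eqref{eq:ff-frostman} with $C=1$. By Lemma \ref{lem:id2} and a count of degrees, the perturbed points $\Gamma(x+h)+h^2Pe(x)$ span an $\F_q$-space of dimension at most $(2d^2+35d)m+4d$. This is smaller than $d+(L-1)b_d(s)$.
\end{remark}

\end{document}
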